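\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vac}{\varnothing}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Re}{\operatorname{Re}}

\title{A Hamiltonian for the relativistic polaron\\ with critical ultraviolet singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We remove the ultraviolet cutoff $\Lambda$ from the relativistic polaron in three space dimensions, a model with critical scaling, for every value of the coupling constant $g$. The kinetic energy of the particle is multiplied by a factor $c_\Lambda\sim(8\pi g^2\log\Lambda)^{1/2}$. After a subtraction of energy and an explicit Weyl transformation, the Hamiltonians then converge in the norm resolvent sense. The limit describes a mobile particle coupled to the field with the original charge $g$. It is asymptotically free, and its field is in a non-Fock representation. For massive bosons we also show that, if the kinetic energy is not renormalised, the ground-state correlation functions converge to those of a static source.
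\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with one particle that is linearly coupled to a scalar Bose field in three dimensions, where both the particle and the bosons have relativistic dispersion relations. The model is known as the relativistic polaron~\cite{Gr73}, the semi-relativistic Nelson model, or the spinless one-particle Yukawa model~\cite{DP}. At total momentum $P\in\R^3$ and with an ultraviolet (UV) cutoff $\Lambda$, its Hamiltonian acts on the Fock space $\cF$ over $L^2(\R^3)$ as
\begin{equation}\label{eq:H}
H_\Lambda(P,c)=c\,\Omega(P-\dG(k))+\dG(\omega)-a(v_\Lambda)-a^*(v_\Lambda).
\end{equation}
Here $v_\Lambda=v1_{|k|<\Lambda}$ and
\[
\Omega(p)=\sqrt{p^2+M^2}-M,\qquad \omega(k)=\sqrt{k^2+m^2},\qquad v(k)=g\,\omega(k)^{-1/2},
\]
with $g,M>0$ and $m\ge0$. The operator is self-adjoint on $D(\dG(\omega))$, and the sign of the interaction is a convention. The parameter $c$ is the limiting velocity of the bare particle, which is usually set to one.

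Our aim is to obtain from~\eqref{eq:H} a Hamiltonian without cutoff in which the particle moves and interacts with the field. We achieve this by letting $c$ depend on $\Lambda$.

\subsection{Ultraviolet scaling}

Suppose that in dimension $d$ both dispersion relations grow like $|k|^\gamma$ and $v(k)\sim|k|^{-\alpha}$. The model is called subcritical if $d-2\alpha<2\gamma$. Lampart~\cite{La} renormalised these models, for $\gamma\in\{1,2\}$, by subtracting finitely many terms of the perturbation series for the energy. For~\eqref{eq:H} we have $d-2\alpha=2\gamma=2$. This is the critical case. Every order of perturbation theory contributes at order $\Lambda$ to the energy, and $g$ does not become small under rescaling.

A small parameter can still arise in another way. Bosons with momenta in a shell of radius $\mu$ and width $\ud\mu$ carry the weight
\[
\int\frac{v^2\,\ud k}{(c\Omega+\omega)^2}\approx\frac{4\pi g^2}{c^2}\,\frac{\ud\mu}{\mu}
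\]
in the dressed particle, if $c$ is large. While such a boson is present the recoil momentum is large, so the kinetic energy is on average insensitive to a small change of $P$. Taking the shell into account therefore reduces the effective velocity by this fraction. This suggests
\[
\frac{\ud c}{\ud\log\mu}=\frac{4\pi g^2}{c},\qquad\text{that is,}\qquad c(\mu)^2\sim8\pi g^2\log\mu .
\]
The effective coupling $g/c(\mu)$ tends to zero at large momenta, so the model should be asymptotically free. The boson cloud should then have the profile $v(k)/(c(|k|)|k|)$, which is asymptotically
\begin{equation}\label{eq:f}
f(k):=\big(8\pi|k|^3\log|k|\big)^{-1/2}\,1_{|k|\ge2}.
\end{equation}
This function does not depend on $g$ and is not square integrable. We will prove that this picture is correct.

\subsection{Main results}

Set $f_\Lambda=f1_{|k|<\Lambda}$ and $W(h)=\exp(a^*(h)-a(h))$.

\begin{thm}\label{thm:main}
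Let $g,M>0$ and $m\ge0$. There exist real numbers $c_\Lambda$, $E_\Lambda$, $\lambda_0$ with
\[
\lim_{\Lambda\to\infty}\frac{c_\Lambda}{\sqrt{8\pi g^2\log\Lambda}}=1,
\]
and self-adjoint operators $H(P)\ge1-\lambda_0$ on $\cF$, such that the following hold.
\begin{enumerate}[1)]
\item For every $P\in\R^3$, in the norm resolvent sense,
\[
\lim_{\Lambda\to\infty}W(f_\Lambda)^*\big(H_\Lambda(P,c_\Lambda)-E_\Lambda\big)W(f_\Lambda)=H(P).
\]
\item As $|P|\to\infty$, we have $\inf\spec H(P)\to\infty$ and, in the strong resolvent sense,
\[
\frac{H(P)}{|P|\sqrt{8\pi g^2\log|P|}}\longrightarrow1 .
\]
\item Let $R(P,\lambda)=(H(P)+\lambda)^{-1}$ for $\lambda\ge\lambda_0$, and $b_k=a_k+f(k)$. For $\Phi\in D(\dG(\omega)^{1/2})$ and almost every $k$,
\[
b_kR(P,\lambda)\Phi=R(P-k,\lambda+\omega(k))\big(b_k+v(k)R(P,\lambda)\big)\Phi .
\]
\end{enumerate}
\end{thm}

The proof is given in Section~\ref{sec:constr}, using two propositions that are established in Section~\ref{sec:flow}.

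The operators $b_k$ represent the original field in the limit. Since $f\notin L^2$, this representation is inequivalent to the Fock representation. Point~3) is the field equation in resolvent form. It shows that the particle remains a point source with the full charge $g$. Point~2) shows that the energy-momentum relation is not flat, and it exhibits the running velocity as a property of the limiting operator.

The second result shows that a renormalisation of the kinetic energy is needed.

\begin{thm}\label{thm:static}
Let $g,M,m>0$ and fix $c>0$. Set $E_\Lambda(P,c)=\inf\spec H_\Lambda(P,c)$. Then $E_\Lambda(P,c)-E_\Lambda(0,c)\to0$ as $\Lambda\to\infty$, locally uniformly in $P$.

Moreover, consider any finite product of operators $a(h)$, $a^*(h)$, with $h$ bounded and of compact support, and resolvents $(H_\Lambda(P,c)-E_\Lambda(0,c)+\lambda)^{-1}$, with $\lambda>0$. Here $h,P,\lambda$ may differ between the factors. Its expectation in the ground state of $H_\Lambda(0,c)$ converges as $\Lambda\to\infty$, and the limit is the same as for the static (van Hove) model $c=0$.
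\end{thm}

This is proved in Section~\ref{sec:static}, independently of Theorem~\ref{thm:main}.

Renormalisation by a subtraction of energy goes back to Nelson~\cite{Ne}. The two-dimensional version of~\eqref{eq:H} is subcritical and was treated in~\cite{Sl,Sch}, and general subcritical models in~\cite{La}. In three dimensions and with $c=1$, Gross~\cite{Gr73} obtained a Hamiltonian on a new Hilbert space by a compactness argument. Deckert and Pizzo~\cite{DP} proved, for $c=1$, small $g$ and small $P$, that $\limsup_\Lambda|\nabla_PE_\Lambda|\le Cg^{1/2}$, whatever the choice of the bare mass $M(\Lambda)$. They concluded that the model is essentially trivial. For fixed $M$, Theorem~\ref{thm:static} gives exact flatness at all couplings and identifies the limit. Theorem~\ref{thm:main} shows that triviality is avoided if one renormalises $c$. Infinite wave function renormalisation has recently been carried out for the van Hove and spin-boson models, and for the infrared problem of the Nelson model~\cite{FHV}. We know of no earlier construction of a limit with a mobile particle for~\eqref{eq:H}.

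Several ideas in the proof come from earlier work. We add the interaction shell by shell, starting at the cutoff, as in~\cite{DP}, where the decrease of the velocity from one shell to the next was observed. The iteration of Feshbach maps on spaces of kernels is due to Bach, Fr\"ohlich and Sigal~\cite{BFS}; see~\cite{Ch} for marginal terms and Ward identities in the infrared setting. We tune the bare parameter by nested intervals, as in~\cite{BS}. The general scheme of an asymptotically free construction is known from the Euclidean Gross--Neveu model~\cite{GK,FMRS}. Two further ingredients are specific to our problem. The first is a norm that records the momentum transfer at each vertex, so that every boson line yields a negative power of $c$. This is why $g$ need not be small. The second is a comparison of ground-state energies that identifies the representation~\eqref{eq:f}.

\begin{rem}
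In contrast with~\cite{La}, we do not obtain an explicit formula for the domain of $H(P)$. The numbers $c_\Lambda$ and $E_\Lambda$ are fixed by a renormalisation condition at a finite scale, and the asymptotic law for $c_\Lambda$ is not claimed to suffice for convergence. We do not treat critical models with $\gamma=2$.
\end{rem}

\subsection{Notation}

We write $\cF(S)$ for the Fock space over $L^2(S)$, $\vac$ for the vacuum, and $\phi(h)=a(h)+a^*(h)$. The pointwise annihilator is $(a_k\Psi)^{(n)}(K)=\sqrt{n+1}\,\Psi^{(n+1)}(k,K)$. Constants implied by $\lesssim$ and $O(\cdot)$ may depend on $g,M,m$ and on the number $L$ introduced below. They never depend on $\Lambda$ or on the scale.

We use three standard facts. First,
\begin{equation}\label{eq:standard}
\|a(h)\Psi\|\le\|\omega^{-1/2}h\|\,\|\dG(\omega)^{1/2}\Psi\|,\qquad
\tfrac12\dG(\omega)-\phi(h)\ge-2\|\omega^{-1/2}h\|^2 .
\end{equation}
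Second, for $v\ge0$ the semigroup of an operator of the form~\eqref{eq:H} preserves the cone of vectors with non-negative components, by Trotter's formula. The same holds for its resolvents below the spectrum, and for its compression to $\vac^\perp$. Third, for any radial $\omega\ge0$ and real radial $v$ with $v,\omega^{-1/2}v\in L^2$, the bottom of the spectrum is smallest at $P=0$. This is \emph{Gross's inequality}~\cite{Gr72}. It follows from Trotter's formula in the Schr\"odinger representation of the field, because $e^{-tc\Omega}$ is the Fourier transform of a probability measure.

\section{Construction of the Hamiltonian}\label{sec:constr}

Let $L$ be a large absolute constant, to be chosen in Section~\ref{sec:flow}, and set
\[
\mu_j=L^j,\qquad\beta=8\pi g^2\log L,\qquad\kappa_j=\sqrt{\beta j}.
\]
Thus $\kappa_j$ is the velocity we expect at momentum $\mu_j$. Define $N$ by $\mu_N<\Lambda\le\mu_{N+1}$, and the shells $S_j=\{\mu_j\le|k|<\min(\mu_{j+1},\Lambda)\}$.

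The system at \emph{level} $j$ consists of the particle and the bosons in $S_j\cup\dots\cup S_N$. We denote its Fock space by $\cF_j$, with $\cF_{N+1}=\mathbb C$. Its Hamiltonian $h_j(P)$ is given by the expression~\eqref{eq:H} on $\cF_j$, and $e_j:=\inf\spec h_j(0)$. Gross's inequality and~\eqref{eq:standard} give
\begin{equation}\label{eq:lower}
H_\Lambda(P,c)\ge e_j+\tfrac12\dG(\omega1_{|k|<\mu_j})+\dG(\omega1_{|k|\ge\Lambda})-8\pi g^2\mu_j .
\end{equation}

Let $Q$ be the projection onto $\vac^\perp$ and regard $v$ as a one-boson vector in $\cF_j$. For $p=(P,z)\in\R^3\times\mathbb C$ we write $\bar p=(P,\bar z)$ and, whenever the inverses exist,
\begin{gather*}
r_j(p)=(h_j(P)-e_j+z)^{-1},\qquad r^\perp_j(p)=\big(Q(h_j(P)-e_j+z)Q\big)^{-1}Q,\\
\chi_j(p)=\vac+r^\perp_j(p)v,\qquad Z_j=\|\chi_j(0)\|^{-2},\qquad\psi_j=Z_j^{1/2}\chi_j(0).
\end{gather*}
The \emph{running velocity} is $c_j:=Z_jc$. The \emph{kernels} of level $j$ are
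\begin{equation}\label{eq:V}
\begin{aligned}
V_0(p)&=Z_j\big(c\,\Omega(P)-e_j+z-\br{v,r^\perp_j(p)v}\big),\\
V_n(p_0,\dots,p_n)&=Z_j\br{\chi_j(\bar p_0),r^\perp_j(p_1)\cdots r^\perp_j(p_{n-1})\chi_j(p_n)},\qquad n\ge1 .
\end{aligned}
\end{equation}
The Schur complement formula reads
\begin{equation}\label{eq:Schur}
r_j(p)=r^\perp_j(p)+Z_jV_0(p)^{-1}\,|\chi_j(p)\rangle\langle\chi_j(\bar p)| .
\end{equation}
Hence the functions
\[
\cM_n(p_0,\dots,p_n):=\br{\psi_j,r_j(p_0)\cdots r_j(p_n)\psi_j}
\]
are finite sums of products of kernels and factors $1/V_0(p_i)$. For example,
\begin{equation}\label{eq:M0}
\cM_0(p)=V_1(0,p)V_0(p)^{-1}V_1(p,0)+V_2(0,p,0).
\end{equation}

The first proposition contains what we need to know about the flow from one level to the next.

\begin{prop}\label{prop:flow}
There exist $L$, $j_0$ and, for each $\Lambda>\mu_{j_0}$, a value $c=c_\Lambda$ with the following properties. For $j_0\le j\le N+1$ the vector $\psi_j$ is well defined and is a non-negative ground state of $h_j(0)$, and:
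\begin{enumerate}[a)]
\item $c_j=\kappa_j(1+O(j^{-1/16}))$ and $0\le e_j-e_{j_0}\lesssim\mu_j$.
\item As $j\to\infty$ we have $(\kappa_j|P|+z)\cM_0(P,z)\to1$. This is uniform in $\Lambda$, in $|P|\le2L\mu_j$, and in $z/(\kappa_j\mu_j)$ in compact subsets of $(0,\infty)$.
\item For fixed $j$ and $\Lambda\to\infty$, the number $e_j-e_{j_0}$ converges. Each $\cM_n$ converges locally uniformly on the set where all $z_i\in[\mu_j,\infty)$.
\end{enumerate}
\end{prop}

We set $E_\Lambda:=e_{j_0}$ and $H_\Lambda(P):=H_\Lambda(P,c_\Lambda)$. The second proposition says that the bosons of large momentum are close to a coherent state. It concerns the operators
\[
\cN_l:=\int_{S_l}(a_k-f(k))^*(a_k-f(k))\,\ud k .
\]

\begin{prop}\label{prop:number}
For all sufficiently large $l\le N$, all $P$, and $j_0\le J\le l$,
\[
\cN_l\le2\mu_l^{-1}\big(H_\Lambda(P)-E_\Lambda\big)+O(l^{-17/16}),\qquad\br{\psi_J,\cN_l\psi_J}\lesssim l^{-17/16}.
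\]
\end{prop}

The error $l^{-17/16}$ is summable, whereas $\int_{S_l}f^2$ is of order $1/l$. Both propositions are proved in Section~\ref{sec:proofs}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The asymptotics of $c_\Lambda=c_{N+1}$ follow from Proposition~\ref{prop:flow}a). Let $\hat H_\Lambda(P)$ be the transformed operator in point~1), and $R_\Lambda(P,\lambda)=(\hat H_\Lambda(P)+\lambda)^{-1}$. With $\lambda_0=1+8\pi g^2\mu_{j_0}$, the bound~\eqref{eq:lower} gives $\hat H_\Lambda(P)+\lambda_0\ge1+\dG(\omega1_{|k|\ge\Lambda})$.

\emph{Step 1: Reduction to bounded momenta.}
Let $J\le N$ be large and let $\Pi_J$ project onto $\cF_{<J}:=\cF(\{|k|<\mu_J\})\subset\cF$. Since $W(f_\Lambda)^*\cN_lW(f_\Lambda)=\dG(1_{S_l})$, summing Proposition~\ref{prop:number} over $l\ge J$ yields
\begin{equation}\label{eq:tight}
1-\Pi_J\le\dG(1_{|k|\ge\mu_J})\lesssim J^{-1/16}\big(\hat H_\Lambda(P)+\lambda_0\big),
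\end{equation}
uniformly in $P$. In the same way, the squared overlap of $\psi_J$ with the coherent state $W(f_\Lambda-f_{\mu_J})\vac$ is $1-O(J^{-1/16})$. Both vectors are non-negative, so their distance is $O(J^{-1/32})$. Define
\[
\iota_J\Phi=\big(W(f_{\mu_J})\Pi_J\Phi\big)\otimes\psi_J\in\cF .
\]
For $\lambda\ge\lambda_0$ we then have
\begin{equation}\label{eq:reduce}
\|W(f_\Lambda)\Pi_J-\iota_J\|+\big\|R_\Lambda(P,\lambda)-\iota_J^*(H_\Lambda(P)-E_\Lambda+\lambda)^{-1}\iota_J\big\|\lesssim J^{-1/32}.
\end{equation}

\emph{Step 2: Convergence of the resolvents.}
Fix $J$. On $\cF_{<J}\otimes\cF_J$ put $\phi=\phi(v_{\mu_J})$ and $\rho=r_J(P-\dG(k),\dG(\omega)+\lambda)$, where the second quantisations act on the first factor. We have $\|(\dG(\omega)+\lambda)\rho\|\le1$. So for large $\lambda$, depending on $J$, the series
\[
\iota_J^*(H_\Lambda(P)-e_J+\lambda)^{-1}\iota_J=\sum_{n\ge0}\iota_J^*\rho(\phi\rho)^n\iota_J
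\]
converges uniformly in $\Lambda$.

The $n$-th term depends on $\Lambda$ only through a factor $\cM_n(p_0,\dots,p_n)$ in its integral kernel. Here $p_i=(P-\sum_{k\in K_i}k,\lambda+\sum_{k\in K_i}\omega(k))$, and the $K_i$ are the intermediate configurations of bosons in $\cF_{<J}$. Note that $|P_i|\le|P|+z_i$ and $|\cM_n|\le\prod_iz_i^{-1}$. Together with Proposition~\ref{prop:flow}c) this gives, at all such arguments,
\[
|\cM_n^\Lambda-\cM_n^{\Lambda'}|\le\varepsilon_{\Lambda,\Lambda'}\prod_iz_i^{-1/2},\qquad\lim_{\Lambda,\Lambda'\to\infty}\varepsilon_{\Lambda,\Lambda'}=0 .
\]
Since $v\ge0$, the $n$-th terms for $\Lambda$ and $\Lambda'$ therefore differ in norm by at most $\varepsilon_{\Lambda,\Lambda'}\lambda^{-1/2}\|\phi\,(\dG(\omega)+\lambda)^{-1/2}\|^n$. Hence the sum converges in norm as $\Lambda\to\infty$.

As $e_J-E_\Lambda$ converges, so does $\iota_J^*(H_\Lambda(P)-E_\Lambda+\lambda)^{-1}\iota_J$ for large $\lambda$. By Vitali's theorem this extends to all $\lambda\ge\lambda_0$. Letting $J\to\infty$ in~\eqref{eq:reduce}, we find that $R_\Lambda(P,\lambda)$ has a norm limit $R(P,\lambda)$. This limit is self-adjoint and satisfies the resolvent identity.

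\emph{Step 3: High energies.}
Let $j\to\infty$. Allow $\Lambda>\mu_j$, $|P|\le L\mu_j$, a number $\tau$ in a compact subset of $(0,\infty)$, and a unit vector $\Phi\in\cF_{<j}$ to depend on $j$, subject to $\br{\Phi,\dG(\omega)\Phi}=o(\mu_j)$. We claim that
\begin{equation}\label{eq:high}
\kappa_j\mu_j\br{\Phi,R_\Lambda(P,\tau\kappa_j\mu_j)\Phi}=\frac1{\tau+|P|/\mu_j}+o(1).
\end{equation}
Put $\lambda=\tau\kappa_j\mu_j$ and use the notation of Step~2 with $J=j$. By~\eqref{eq:reduce} we may replace $W(f_\Lambda)\Phi$ by $\iota_j\Phi$. By~\eqref{eq:standard} we have $\|\rho^{1/2}\phi\rho^{1/2}\|\lesssim(\mu_j/\lambda)^{1/2}\to0$, and also $e_j-E_\Lambda=o(\lambda)$. So the left side of~\eqref{eq:high} equals
\[
\kappa_j\mu_j\br{\Phi',\cM_0(P-\dG(k),\lambda+\dG(\omega))\Phi'}+o(1),\qquad\Phi'=W(f_{\mu_j})\Phi .
\]
Since $\int\omega f_{\mu_j}^2=o(\mu_j)$, we have $\br{\Phi',\dG(\omega)\Phi'}=o(\mu_j)$. Thus $|\dG(k)|\le\dG(\omega)=o(\mu_j)$ except on a part of $\Phi'$ of norm $o(1)$. Now~\eqref{eq:high} follows from Proposition~\ref{prop:flow}b) and $\cM_0\le1/\lambda$.

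\emph{Step 4: Proof of 1).}
Fix $P$ and a vector $\Phi\in D(\dG(\omega))$ that lies in some $\cF_{<J}$. Such vectors are dense. By~\eqref{eq:high}, $\lambda R(P,\lambda)\to1$ weakly along $\lambda=\kappa_j\mu_j$. The kernel of $R(P,\lambda)$ is independent of $\lambda$ by the resolvent identity, so it is trivial. Hence $R(P,\lambda)$ is the resolvent of a densely defined self-adjoint operator $H(P)\ge1-\lambda_0$.

\emph{Step 5: Proof of 2).}
Choose $j$ with $\mu_j\le|P|<\mu_{j+1}$. Then $T:=|P|\sqrt{8\pi g^2\log|P|}=\kappa_j|P|(1+o(1))$. By~\eqref{eq:high}, $(H(P)/T+\tau)^{-1}\to(1+\tau)^{-1}$ weakly for every $\tau>0$. So the spectral measure of $H(P)/T$ in any unit vector converges to the point mass at $1$. This is the strong resolvent convergence.

Suppose that $\inf\spec H(P)<B$ along a sequence $|P|\to\infty$. By~1) there are $\Lambda>\mu_j$ and unit vectors $\Psi$ with $\br{\Psi,\hat H_\Lambda(P)\Psi}\le B$. Let $J=\lfloor j/2\rfloor$ and $\Phi=\Pi_J\Psi/\|\Pi_J\Psi\|$. Then $\|\Phi-\Psi\|\to0$ by~\eqref{eq:tight}, and $\br{\Phi,\dG(\omega)\Phi}\lesssim\mu_J=o(\mu_j)$ by~\eqref{eq:lower}. So~\eqref{eq:high} gives
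\[
\kappa_j\mu_j\br{\Psi,R_\Lambda(P,\kappa_j\mu_j)\Psi}\le\tfrac12+o(1).
\]
By Jensen's inequality the left side is at least $\kappa_j\mu_j/(\kappa_j\mu_j+B)$, which tends to $1$. This is a contradiction.

\emph{Step 6: Proof of 3).}
With $R_\Lambda,f_\Lambda,v_\Lambda$ in place of $R,f,v$, the identity is the pull-through formula
\begin{equation}\label{eq:pull}
a_kH_\Lambda(P,c)=\big(H_\Lambda(P-k,c)+\omega(k)\big)a_k-v_\Lambda(k),
\end{equation}
conjugated with $W(f_\Lambda)$. By~1) and dominated convergence, each $n$-boson component of either side converges in $L^2_{\rm loc}(\R^3\setminus\{0\};L^2(\R^{3n}))$.
\end{proof}

\section{Construction of the flow}\label{sec:flow}

In this section and the appendix, $C$ denotes absolute constants. In particular they do not depend on $L$ or on the constant $A$ below. We choose first $A$, then $L\ge\max(A,2)^8$, and finally $j_0$, which may depend on $g,M,m$. All statements are for $j\ge j_0$. We set
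\[
s=\tfrac1{100},\qquad\delta_j=\kappa_j^{-15/8}.
\]
For the proof of Proposition~\ref{prop:number} we need some freedom in the data. In Sections~\ref{sec:norms} and~\ref{sec:step} we allow $v,\omega$ to be any radial functions with
\begin{equation}\label{eq:data}
0<v\le g\mu_j^{-1/2},\qquad\tfrac12\mu_j\le\omega\le2\mu_{j+1}\qquad\text{on }S_j .
\end{equation}

\subsection{Spaces of kernels}\label{sec:norms}

We write the kernels of level $j$ as
\[
V_0=c_j\Omega(P)+z+w_0,\qquad V_1=1+w_1,\qquad V_n=w_n\quad(n\ge2),
\]
and put $w^{(j)}=(w_n)_{n\ge0}$. Where they are defined, these functions are jointly $C^2$ and holomorphic in the $z_i$. If $V_0(0)=0$, then
\begin{equation}\label{eq:vanish}
w_0(0)=0,\qquad\nabla_{P,z}w_0(0)=0,\qquad w_1(0,0)=0 .
\end{equation}
This follows from rotation invariance, the choice of $Z_j$, and the Ward identity $\partial_zV_0(p)=V_1(p,p)$, which is immediate from~\eqref{eq:V}.

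We use the weights
\begin{gather*}
|p|_j=\frac{\kappa_j|P|+|z|}{\mu_j},\qquad\br p_j=1+|p|_j,\\
\varrho_j(z)=\Big(1+\frac{|z|}{\mu_j}\Big)^{-1/2},\qquad\theta_j(\xi)=\Big(1+\frac{\kappa_j|\xi|}{\mu_j}\Big)^{-1/8}.
\end{gather*}
The symbol $\partial^\alpha$ denotes a product of the scaled derivatives $\mu_j\partial_{z_i}$ and $(\mu_j/\kappa_j)\nabla_{P_i}$.

\begin{definition}
Let $F$ be a function of $p_0,\dots,p_n$ on the set where all $\Re z_i>-\mu_j/8$. For $n\in\{0,1\}$ we set $|F|_j=\sup\mu_j^{n-1}\br{p_0}_j^{-s}\br{p_n}_j^{-s}|F|$. For $n\ge2$ we let $|F|_j$ be the infimum of the total masses of the positive measures $\nu$ on $\R^{3n}$ for which
\begin{equation}\label{eq:norm}
|F|\le A^n\mu_j^{1-n}\br{p_0}_j^s\br{p_n}_j^s\prod_{i=1}^{n-1}\varrho_j(z_i)\int\prod_{i=1}^n\theta_j(P_i-P_{i-1}-K_i)\,\ud\nu(K)
\end{equation}
holds at all points. For a sequence $w=(w_n)$ we define
\[
\|w\|_j=\sup\big\{|\partial^\alpha w_n|_j:\ n\ge0,\ |\alpha|\le2,\ (n,\alpha)\ne(0,0)\big\}.
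\]
The stronger norms $|\cdot|_j^+$ and $\|\cdot\|_j^+$ are defined in the same way, with $A/2$ in place of $A$ and on the larger set $\Re z_i>-\mu_j/4$.
\end{definition}

The triangle inequality, also for series, follows by adding the measures. The next lemma expresses that $w$ is irrelevant in the sense of the renormalisation group.

\begin{lem}\label{lem:scale}
If $w$ satisfies~\eqref{eq:vanish}, then $\|w\|_j^+\le CL^{-s}\|w\|_{j+1}$. Moreover, for $n\ge2$, the bound~\eqref{eq:norm} at level $j+1$ implies~\eqref{eq:norm} at level $j$, with the same $\nu$ and with $AL^{-1/8}\le1$ in place of $A$.
\end{lem}

\begin{proof}
We have $|p|_{j+1}\le2|p|_j/L$, $\varrho_{j+1}\le L^{1/2}\varrho_j$ and $\theta_{j+1}\le L^{1/8}\theta_j$. Passing from level $j+1$ to level $j$ multiplies each scaled derivative by at most $2/L$. For $n\ge2$ the right side of~\eqref{eq:norm} thus gains the factor $L^{1-n+(n-1)/2+n/8}\le L^{-n/8}$. The derivatives of $w_1$ and the second derivatives of $w_0$ gain $C/L$.

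It remains to consider $w_1$ and the first derivatives of $w_0$. By~\eqref{eq:vanish} and the mean value theorem, the first level-$(j+1)$ derivatives of $w_0$ are bounded by $C\mu_{j+1}|p|_{j+1}^{2s}\|w\|_{j+1}$. This gives the gain $CL^{-2s}$. If $|p_0|_{j+1},|p_1|_{j+1}\le1$, then in the same way $|w_1|\le C(|p_0|_{j+1}^s+|p_1|_{j+1}^s)\|w\|_{j+1}$. Otherwise one of the two arguments has $\br{p_i}_{j+1}\le4\br{p_i}_j/L$. In both cases the gain is $CL^{-s}$.
\end{proof}

\begin{definition}
Level $j$ is \emph{regular} if $Q(h_j(P)-e_j)Q\ge\frac14\mu_jQ$ for all $P$, and
\begin{gather}
V_0(0)=0,\qquad\tfrac14\kappa_j\le c_j\le4\kappa_j,\qquad\|w^{(j)}\|_j\le\delta_j,\notag\\
|V_0(p)|\ge\tfrac1{16}\mu_j|p|_j^{1-s}\qquad\text{for }\Re z\ge0,\ |p|_j\ge1 .\label{eq:ell}
\end{gather}
\end{definition}

Since $\Omega(P)\ge|P|-M$ and $\kappa_jM/\mu_j\to0$, we have
\begin{equation}\label{eq:free}
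|c\,\Omega(P)+z|\ge\tfrac18\mu_j|p|_j\qquad\text{for }c\ge\tfrac14\kappa_j,\ \Re z\ge0,\ |p|_j\ge\tfrac14 .
\end{equation}
At level $N+1$ we have $w=0$. So this level is regular for $\frac14\kappa_{N+1}\le c\le4\kappa_{N+1}$.

We will compare two systems, which may have different $\Lambda$ and $c$, and mark the second by a prime. Their distance at level $j$ is
\[
d_j=\Delta_j^c+\Delta_j^w,\qquad\Delta_j^c=|\log(c_j/c_j')|,\qquad\Delta_j^w=\|w^{(j)}-w'^{(j)}\|_j .
\]

\subsection{The renormalisation step}\label{sec:step}

Let level $j+1$ be regular, with kernels $V_n$, and put $G=1/V_0$. The effect of the shell $S_j$ is described by graphs.

A \emph{graph} with $n\ge0$ external legs and $\ell\ge1$ lines has $I=n+2\ell$ legs, numbered $1,\dots,I$. Of these, $n$ are marked as external. The others are internal and are joined in pairs by the lines $b=1,\dots,\ell$. \emph{Gap} $i$ lies between legs $i$ and $i+1$. Let $o_i$ be the number of lines that pass over it, and $a(i)$ the number of external legs before it. We assign to gap $i$ the argument
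\[
q_i=p_{a(i)}+\sum_{b\text{ over gap }i}\big(-k_b,\omega(k_b)\big),
\]
and put $q_0=p_0$, $q_I=p_n$. Finally, some of the gaps with $o_i\ge1$ are marked as \emph{cuts}. They divide the legs into blocks.

A block with legs $i+1,\dots,i+r$ contributes the factor $V_r(q_i,\dots,q_{i+r})$, and a cut $i$ contributes $G(q_i)$. The value of the graph is the product of these factors, integrated against $\prod_bv(k_b)^2\ud k_b$ over $S_j^\ell$. Let $U_n(p_0,\dots,p_n)$ be the sum over all graphs with $n$ external legs. The leading part of $U_0$ is
\[
\Sigma(p)=\int_{S_j}v(k)^2\,G(P-k,z+\omega(k))\,\ud k .
\]

\begin{lem}\label{lem:graphs}
There is an absolute constant $A$ such that the series $U_n$ and their derivatives up to order two converge locally uniformly for $\Re z_i>-\mu_j/4$, and:
\begin{enumerate}[a)]
\item $\|U\|_j^+\lesssim\kappa_j^{-39/20}$, and $|\partial^\alpha(U_0-\Sigma)|_j^+\lesssim\kappa_j^{-17/8}$ for $|\alpha|\le1$.
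\item For two systems that are regular at level $j+1$ and have the same $S_j$, with the same $v,\omega$ on it,
\[
|U_0-U_0'|_j^++\|U-U'\|_j^+\lesssim\kappa_j^{-1/4}d_{j+1}.
\]
\end{enumerate}
\end{lem}

This is proved in Appendix~\ref{app}. Let $V_n^\sharp$ be defined by~\eqref{eq:V} for the operator $h_j$, but with the old constants $e_{j+1},Z_{j+1}$ in place of $e_j,Z_j$ throughout.

\begin{lem}\label{lem:expand}
We have $Q(h_j(P)-e_{j+1})Q\ge\frac14\mu_jQ$. For $\Re z_i>-\mu_j/4$,
\[
V_0^\sharp=V_0-U_0,\qquad V_n^\sharp=V_n+U_n\quad(n\ge1).
\]
\end{lem}

\begin{proof}
On $\cF_j=\cF(S_j)\otimes\cF_{j+1}$ write $h_j=h^0-\phi$, with $\phi=\phi(v1_{S_j})$. Let $\rho(p)=(Q(h^0(P)-e_{j+1}+z)Q)^{-1}Q$. This operator preserves the configuration $K$ of bosons in $S_j$. If $K$ is empty it acts as $r^\perp_{j+1}(p)$. Otherwise it acts as $r_{j+1}(p+\sum_{k\in K}(-k,\omega(k)))$.

Let the $z_i$ be large and real, and put $\chi^0=\vac\otimes\chi_{j+1}$. The objects that enter $V_n^\sharp$ are then given by the Neumann series
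\[
r^{\perp\sharp}=\sum_{i\ge0}\rho(\phi\rho)^i,\qquad\chi^\sharp=\sum_{i\ge0}(\rho\phi)^i\chi^0,\qquad V_0^\sharp(p)=V_0(p)-Z_{j+1}\br{\chi^0(\bar p),\phi\chi^\sharp(p)}.
\]
The last two follow from the equations $(h^0-e_{j+1}+z)\chi^0=Z_{j+1}^{-1}V_0\vac$ and $(h_j-e_{j+1}+z)\chi^\sharp=Z_{j+1}^{-1}V_0^\sharp\vac$.

Insert these series into~\eqref{eq:V}. Regard each $\phi$ as an internal leg, and each passage from $p_{a-1}$ to $p_a$ as an external leg. There is then exactly one factor $\rho$ between consecutive legs. Wick's theorem in $\cF(S_j)$ produces the lines and the arguments $q_i$. In each gap with $o_i\ge1$ we insert~\eqref{eq:Schur}, and its rank-one part is a cut. This proves the identities for large $z_i$.

Let $B=Q(h_j(P)-e_{j+1})Q$ on $\vac^\perp$. By Lemma~\ref{lem:graphs} and the identity for $n=0$, the function $\br{v,(B+z)^{-1}v}$ extends holomorphically to $\Re z>-\mu_j/4$. So the spectral measure of $v$ is supported in $[\mu_j/4,\infty)$. The same is then true for $u=(B+\lambda)^{-1}v$, with $\lambda$ large. All components of $u$ are strictly positive, by the Neumann series in the full interaction. If $|\Phi|\le Ru$ for some $R>0$, positivity gives
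\[
\|e^{-tB}\Phi\|\le R\|e^{-tB}u\|\le Re^{-t\mu_j/4}\|u\|\qquad(t\ge0).
\]
So the spectral measure of $\Phi$ is also supported in $[\mu_j/4,\infty)$. These vectors are dense, whence $B\ge\mu_j/4$. The identities now extend by analyticity.
\end{proof}

\begin{thm}\label{thm:step}
Let level $j+1$ be regular and put $D=c_{j+1}\Omega+\omega$. Then
\begin{align}
0\le\zeta_j:=e_{j+1}-e_j&=\int_{S_j}\frac{v^2}{D}+O(\mu_j\kappa_j^{-17/8}),\label{eq:zeta}\\
Y_j:=\frac{c_{j+1}}{c_j}&=1+\int_{S_j}\frac{v^2}{D^2}+O(\kappa_j^{-17/8}).\label{eq:Y}
\end{align}
Level $j$ is regular provided that $\frac14\kappa_j\le c_j\le4\kappa_j$. For two systems as in Lemma~\ref{lem:graphs}b),
\begin{equation}\label{eq:Lip}
\frac{|\zeta_j-\zeta_j'|}{\mu_j}+|Y_j-Y_j'|\lesssim\kappa_j^{-1/4}d_{j+1},\qquad
\Delta^w_j\le\tfrac14\Delta^w_{j+1}+O(\kappa_j^{-1/4})\,d_{j+1}.
\end{equation}
\end{thm}

\begin{proof}
We drop the index $j$ from $\mu,\kappa,\delta$ and write $w=w^{(j+1)}$. Put $X_0=w_0-U_0$ and $X_n=w_n+U_n$ for $n\ge1$. Since $\frac{39}{20}>\frac{15}8$, Lemmas~\ref{lem:scale} and~\ref{lem:graphs} give
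\begin{equation}\label{eq:X}
\|X\|_j^+\le CL^{-s}\delta,\qquad\|X-X'\|_j^+\le CL^{-s}\Delta^w_{j+1}+O(\kappa^{-1/4})\,d_{j+1}.
\end{equation}

\emph{Energy and velocity.}
For real $|z|\le\mu/8$ let $F(z)=V_0^\sharp(0,z)=z+X_0(0,z)$. Then $\partial_zF=1+O(\delta)$. On $S_j$ the function $D$ is of order $\kappa\mu$, and $\int_{S_j}v^2\lesssim\mu^2$. At the point $(-k,z+\omega(k))$ we have $|w_0|\lesssim\mu\delta\kappa^{1+2s}$ and $|\partial_zw_0|\lesssim\delta\kappa^{2s}$. Hence, for $z=O(\mu/\kappa)$,
\[
\Sigma(0,z)=\big(1+O(\kappa^{-7/4})\big)\int_{S_j}\frac{v^2}D,\qquad-\partial_z\Sigma(0,z)=\big(1+O(\kappa^{-7/4})\big)\int_{S_j}\frac{v^2}{D^2}.
\]
The two integrals are $O(\mu/\kappa)$ and $O(\kappa^{-2})$. In particular $F(0)=O(\mu/\kappa)$, so $F$ has a zero $\zeta=O(\mu/\kappa)$.

By Lemma~\ref{lem:expand} and the Schur complement, $h_j(0)-e_{j+1}+\zeta$ is non-negative and has a kernel. Thus $\zeta=\zeta_j$. The trial state $\vac\otimes\psi_{j+1}$ shows that $\zeta\ge0$. The Ward identity gives $\partial_zF(\zeta)=Z_{j+1}/Z_j=Y_j$. By~\eqref{eq:vanish} we have $w_0(0,\zeta)=O(\mu\delta\kappa^{-2})$ and $\partial_zw_0(0,\zeta)=O(\delta/\kappa)$. Now~\eqref{eq:zeta} and~\eqref{eq:Y} follow from Lemma~\ref{lem:graphs}a).

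\emph{Regularity.}
Write $\zeta$ also for the point $(0,\zeta)$. The kernels of level $j$ are $Y_j^{-1}V_n^\sharp(p_0+\zeta,\dots,p_n+\zeta)$. The operator inequality and $V_0^{(j)}(0)=0$ are thus clear. Moreover $w^{(j)}=Y_j^{-1}T_\zeta X$, where
\begin{align*}
(T_\zeta X)_0(p)&=X_0(p+\zeta)-X_0(\zeta)-z\,\partial_zX_0(\zeta),\\
(T_\zeta X)_1(p_0,p_1)&=X_1(p_0+\zeta,p_1+\zeta)-X_1(\zeta,\zeta),
\end{align*}
and $T_\zeta$ just shifts all arguments for $n\ge2$. A shift by a complex $|\zeta|<\mu/8$ changes each weight by a factor of at most $2$. So $\|T_\zeta X\|_j\le C\|X\|_j^+$, with measures in~\eqref{eq:norm} that do not depend on $\zeta$. For large $L$, \eqref{eq:X} gives $\|w^{(j)}\|_j\le\delta$.

For $1\le|p|_j\le L$, the bound~\eqref{eq:ell} follows from~\eqref{eq:free} and $|w_0^{(j)}(p)|\lesssim\mu\delta$. For $|p|_j\ge L$ and $\Re z\ge0$ we have $|p+\zeta|_{j+1}\ge|p|_j/L\ge1$. Then~\eqref{eq:ell} at level $j+1$ and $|U_0|_j^+=o(1)$ (see Appendix~\ref{app}) give
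\[
Y_j|V_0^{(j)}(p)|\ge\tfrac1{16}L^s\mu|p|_j^{1-s}-o(1)\,\mu\br p_j^{2s}.
\]
Since $L^s>1$ and $Y_j\to1$, this implies~\eqref{eq:ell}.

\emph{Comparison.}
By~\eqref{eq:vanish} and Lemma~\ref{lem:graphs}b), both $X_0-X_0'$ and $\mu\partial_z(X_0-X_0')$ are $O(\mu\kappa^{-1/4}d_{j+1})$ at the point $\zeta'$. Since $\partial_zF\ge\frac12$ and $\mu|\partial_z^2F|\le1$, this proves the first part of~\eqref{eq:Lip}. Cauchy's estimate in $\zeta$ gives
\[
\|(T_\zeta-T_{\zeta'})X\|_j\le C\mu^{-1}|\zeta-\zeta'|\,\|X\|_j^+.
\]
The second part now follows from~\eqref{eq:X}, for large $L$.
\end{proof}

\subsection{Proof of Propositions~\ref{prop:flow} and~\ref{prop:number}}\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
For the original $v,\omega$ and $j<N$, the integral in~\eqref{eq:Y} equals $\frac12\beta c_{j+1}^{-2}(1+O(\kappa_j^{-1}))$. If level $j+1$ is regular, we therefore have
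\begin{equation}\label{eq:beta}
c_{j+1}^2-c_j^2=\beta+O(j^{-1/16}).
\end{equation}
For $j=N$ the left side is $O(1)$.

We claim that for each $j=N,\dots,j_0$ there is a compact interval of values of $c$ with two properties. On this interval the levels $N+1,\dots,j$ are regular, and $c\mapsto c_j$ maps it onto $[\kappa_j/2,2\kappa_j]$. Note that these maps are continuous, by~\eqref{eq:Lip}. For $j=N$ the claim holds because $c$ may range over $[\kappa_{N+1}/4,4\kappa_{N+1}]$ and $c_N/c=1+O(1/N)$. Suppose it holds for $j+1$. By~\eqref{eq:beta},
\begin{align*}
c_{j+1}=2\kappa_{j+1}&\quad\text{gives}\quad c_j^2=4\kappa_j^2+3\beta+o(1),\\
c_{j+1}=\tfrac12\kappa_{j+1}&\quad\text{gives}\quad c_j^2=\tfrac14\kappa_j^2-\tfrac34\beta+o(1).
\end{align*}
So some subinterval is mapped onto $[\kappa_j/2,2\kappa_j]$, and level $j$ is regular on it. This proves the claim.

We choose $c_\Lambda$ in the last of these intervals so that the renormalisation condition
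\[
c_{j_0}=\kappa_{j_0}
\]
holds. By regularity and positivity of $r_j^\perp(0)$, each $\psi_j$ is a non-negative ground state. Summing~\eqref{eq:beta} and~\eqref{eq:zeta} proves~a).

In the situation of~b) we have $\br p_j=O(\kappa_j)$. Hence $V_1(0,p)$ and $V_1(p,0)$ are $1+O(\delta_j\kappa_j^s)$, and
\[
V_0(p)=c_j\Omega(P)+z+O(\mu_j\delta_j\kappa_j^{1+2s}),\qquad V_2(0,p,0)=O(\delta_j/\mu_j).
\]
Since $\kappa_j\delta_j\to0$ and $c_j/\kappa_j\to1$, part~b) follows from~\eqref{eq:M0}.

For~c), compare two cutoffs $\Lambda<\Lambda'$. The shells with $j<N$ agree. For large $j_0$, \eqref{eq:Lip} gives
\[
|\Delta_j^c-\Delta_{j+1}^c|\le\tfrac18d_{j+1},\qquad\Delta_j^w\le\tfrac14\Delta_{j+1}^w+\tfrac18d_{j+1}\qquad(j_0\le j<N).
\]
If $\Delta_{j+1}^c>\Delta_{j+1}^w$, then $\Delta_j^c>\frac34\Delta_{j+1}^c>\Delta_j^w$. This inequality would propagate down to $j_0$, where $\Delta^c_{j_0}=0$. Hence $\Delta_j^c\le\Delta_j^w$ for all $j\le N$. It follows that $\Delta_j^w\le\frac12\Delta_{j+1}^w$, and so
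\[
d_j\le4\delta_N\,2^{j-N}.
\]
Thus $c_j$ and all kernels of level $j$ converge locally uniformly as $\Lambda\to\infty$. So does each $\zeta_j$, by~\eqref{eq:Lip}. In view of~\eqref{eq:Schur} and~\eqref{eq:ell}, this proves~c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:number}]
Put $t=\mu_l/2$ and $D=c_{l+1}\Omega+\omega$. By Proposition~\ref{prop:flow}a) and~\eqref{eq:f},
\begin{equation}\label{eq:profile}
v/D=f\,\big(1+O(l^{-1/16})\big)\quad\text{on }S_l,\qquad\int_{S_l}f^2\lesssim1/l .
\end{equation}
Consider a second system, marked by a tilde, with the same $\Lambda$ and $c$. On $S_l$ only, we replace $\omega$ by $\omega-t$ and $v$ by $v-tf$. For large $l$ these data satisfy~\eqref{eq:data}. The levels above $l$ are unchanged, and for $i\le l$ we have
\begin{equation}\label{eq:tilde}
h_i(P)-t\cN_l=\tilde h_i(P)-t\int_{S_l}f^2 .
\end{equation}

Let $j=l-\lceil\sqrt l\,\rceil$. Each step from level $l+1$ down to level $j$ changes the velocity by a factor $1+O(1/l)$. So, inductively, $c_i$ and $\tilde c_i$ both equal $c_{l+1}(1+O((l+1-i)/l))$, and these levels of the second system are regular. By~\eqref{eq:zeta},
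\[
\sum_{i=j}^{l-1}|\tilde\zeta_i-\zeta_i|\lesssim\sum_{i=j}^{l-1}\mu_i\big((l-i)l^{-3/2}+l^{-17/16}\big)\lesssim\mu_ll^{-17/16}.
\]
For the modified shell we use the identity
\[
\frac{(v-tf)^2}{D-t}-\frac{v^2}D+tf^2=\frac{tD}{D-t}\Big(\frac vD-f\Big)^2 .
\]
With~\eqref{eq:zeta} and~\eqref{eq:profile} it gives $\tilde\zeta_l-\zeta_l+t\int_{S_l}f^2=O(\mu_ll^{-17/16})$. Now apply Gross's inequality to $\tilde h_i$ in~\eqref{eq:tilde}. We obtain, for all $P$,
\begin{equation}\label{eq:hard}
h_i(P)-t\cN_l\ge e_i-O(\mu_ll^{-17/16})\qquad(j\le i\le l).
\end{equation}

By~\eqref{eq:standard}, adding any of the bosons with $|k|<\mu_j$ or $|k|\ge\Lambda$ lowers the bound for $i=j$ by at most $8\pi g^2\mu_j\lesssim\mu_lL^{-\sqrt l}$. Since $e_i$ increases with $i$, \eqref{eq:hard} thus extends to all $j_0\le i\le l$. It also holds with $H_\Lambda(P),E_\Lambda$ in place of $h_i(P),e_i$. This is the first claim. The second follows by taking the expectation of~\eqref{eq:hard} in $\psi_J$, with $i=J$ and $P=0$.
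\end{proof}

\section{The limit with fixed velocity}\label{sec:static}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
Write $K(P)=H_\Lambda(P,c)-E_\Lambda(0,c)\ge0$ and $R(P,\lambda)=(K(P)+\lambda)^{-1}$. For $m>0$ the operator $K(0)$ has a unique normalised ground state $\psi\ge0$, see~\cite{Gr72,Fr,Mo}. By~\eqref{eq:pull},
\begin{equation}\label{eq:pullgs}
\begin{aligned}
a_k\psi&=v_\Lambda(k)R(-k,\omega(k))\psi,\\
a_ka_{k'}\psi&=R(-k-k',\omega(k)+\omega(k'))\big(v_\Lambda(k)a_{k'}+v_\Lambda(k')a_k\big)\psi .
\end{aligned}
\end{equation}
Hence $\|a_k\psi\|\le v(k)/\omega(k)$ and $\|a_ka_{k'}\psi\|\le v(k)v(k')/(\omega(k)\omega(k'))$.

As $\Omega$ is $1$-Lipschitz, we have the pointwise inequality $K(-k)\psi\le c|k|\psi$. The resolvent preserves positivity, so also pointwise
\[
a_k\psi\ge u_\Lambda(k)\psi,\qquad u_\Lambda(k)=\frac{v_\Lambda(k)}{c|k|+\omega(k)},\qquad\lim_{\Lambda\to\infty}\|u_\Lambda\|=\infty .
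\]

Let $1_r$ be the projection onto $\{|\dG(k)|\le r\}$. In a configuration $k_1,\dots,k_n$ with sum $\xi$, let $X$ be the number of indices with $|\xi-k_i|\le r$. Then $\int\|1_ra_k\psi\|^2\ud k=\br{\psi,X\psi}$. We have $X\le1+X(X-1)$, and any two of the momenta counted by $X$ are within $2r$ of each other. Thus
\[
\|u_\Lambda\|^2\|1_r\psi\|^2\le1+\iint_{|k-k'|\le2r}\|a_ka_{k'}\psi\|^2\,\ud k\,\ud k'\lesssim1+r^3\int\frac{v^4}{\omega^4}<\infty .
\]
So $\|1_r\psi\|\to0$ for every $r$. That is, the momentum of the bare particle escapes to infinity.

By uniqueness, $\psi$ is invariant under $k\mapsto-k$. For $r\ge2|P|$ we therefore have
\begin{align*}
\br{\psi,K(P)\psi}&=\tfrac c2\big\langle\psi,\big(\Omega(\dG(k)+P)+\Omega(\dG(k)-P)-2\Omega(\dG(k))\big)\psi\big\rangle\\
&\le c|P|\,\|1_r\psi\|^2+cP^2/r .
\end{align*}
Letting first $\Lambda\to\infty$ and then $r\to\infty$ proves the first claim.

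It also follows that $\|(R(P,\lambda)-\lambda^{-1})\psi\|^2\le\lambda^{-3}\br{\psi,K(P)\psi}\to0$. Consequently
\begin{equation}\label{eq:prod}
\br{\psi,R(P_1,\lambda_1)\cdots R(P_n,\lambda_n)\psi}\longrightarrow(\lambda_1\cdots\lambda_n)^{-1}.
\end{equation}
In a general product, move the annihilation operators to the right and the creation operators to the left. We do this using the commutation relations, \eqref{eq:pull}, \eqref{eq:pullgs} and their adjoints. The result is a finite sum of integrals, over compact sets, of uniformly bounded expectations of the form~\eqref{eq:prod}. The coefficients depend neither on $c$ nor, for large $\Lambda$, on $\Lambda$. For $c=0$ the relation~\eqref{eq:prod} is an equality. Dominated convergence completes the proof.
\end{proof}

\appendix
\section{Bounds on graphs}\label{app}

Here we prove Lemma~\ref{lem:graphs}. All weights and scaled derivatives refer to level $j$, and we omit this index. For $q=(\xi,z)$ put $y(q)=\kappa|\xi|/\mu$. Note that $\Re z(q_i)\ge o_i\mu/4$ whenever $o_i\ge1$.

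\paragraph{The propagator.}
Let $\Re z\ge\mu/4$. Then $|V_0(q)|\ge C^{-1}\mu\br q^{1-s}$. For $|q|_{j+1}\ge1$ this follows from~\eqref{eq:ell}. Otherwise it follows from~\eqref{eq:free} and $|w_0|\lesssim\mu\delta$. Since $|\nabla\Omega|\le1$ and $|\nabla^2\Omega(\xi)|\le C/|\xi|$, Lemma~\ref{lem:scale} gives
\[
|\partial^\alpha V_0|\le C\mu\br q^{2s}\sigma_\alpha\qquad(1\le|\alpha|\le2),
\]
where $\sigma_\alpha=1$ for $|\alpha|\le1$ and $\sigma_\alpha=1+1/y(q)$ for $|\alpha|=2$. The same bound holds for $V_0-V_0'$ with an additional factor $d=d_{j+1}$, and $|V_0-V_0'|\le Cd\mu\br q^{1+2s}$. Using $G-G'=GG'(V_0'-V_0)$, we obtain for $|\alpha|\le2$
\begin{equation}\label{eq:G}
|\partial^\alpha G|\le C\mu^{-1}\br q^{-1+s}\sigma_\alpha,\qquad|\partial^\alpha(G-G')|\le Cd\mu^{-1}\br q^{-1+4s}\sigma_\alpha .
\end{equation}
For $\alpha\ne0$, the exponent in the first bound improves to $-2+4s$.

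\paragraph{The integrand of a graph.}
Write $V_1=1+w_1$ and distribute up to two derivatives by the Leibniz rule. This produces at most $C^I$ terms. We call a term \emph{bare} if it contains no factor $w_r$, $r\ge1$. At most one cut of a term carries a factor $1+1/y$, which we denote by $\sigma$. If there is none, we set $\sigma=1$.

We bound the blocks with $r\ge2$ legs by the second statement of Lemma~\ref{lem:scale}. Such a block supplies a factor $\varrho$ for each of its inner gaps and a factor $\theta$ for each of its legs, with no power of $A$. Each cut absorbs the factors $\br{q_i}^s$ of the two adjacent blocks. By~\eqref{eq:G}, what remains of it is at most a constant times
\begin{equation}\label{eq:split}
\mu^{-1}\br{q_i}^{-3/4}\le\mu^{-1}\varrho(z(q_i))\,\theta(\xi_i)^2 .
\end{equation}
We give one of the two factors $\theta(\xi_i)$ to each adjacent leg.

A leg $1<i<I$ that forms a block by itself then receives $\theta(\xi_{i-1})\theta(\xi_i)\le\theta(\xi_i-\xi_{i-1})$. If the first or last leg forms a block by itself, it is internal and receives $\theta(P_0-k_b)$ or $\theta(P_n-k_b)$. Now the momentum transfer $\xi_i-\xi_{i-1}$ equals $P_a-P_{a-1}$ at the $a$-th external leg, and $\pm k_b$ at the ends of line $b$. So the term is bounded by
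\begin{equation}\label{eq:term}
C^I\varepsilon\,\mu^{1-I}\br{p_0}^s\br{p_n}^s\,\sigma\prod_{i=1}^{I-1}\varrho(z(q_i))\int\Theta\,\prod_{a=1}^n\theta(P_a-P_{a-1}-K_a)\,\ud\nu .
\end{equation}
Here $\varepsilon=1$ for bare terms and $\varepsilon=\delta$ otherwise. The probability measure $\nu$ is the joint law of the shifts at all legs, and it does not depend on the $p_a$ or $k_b$. Finally
\[
\Theta=\prod_{b=1}^\ell\theta(k_b-B_b)\,\theta(k_b-B_b'),
\]
where $B_b,B_b'$ depend only on these shifts and on $P_0,P_n$.

\paragraph{The sum over pairings.}
For the gap after the $a$-th external leg, $a<n$, we use $\varrho(z(q_i))\le C\varrho(z_a)$. This holds because $|z_a+t|\ge|z_a|-\mu/2$ for $t\ge0$. These are the factors required in~\eqref{eq:norm}. For the gap after an internal leg we use $\varrho(z(q_i))\le2(1+o_i)^{-1/2}$.

There are at most $3^I$ ways of labelling the legs as external, opening or closing. Such a labelling fixes the $o_i$, with $o_I=0$. The number of compatible pairings is
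\[
\prod_{i\text{ closing}}(1+o_i)=\prod_{i\text{ opening}}o_i\le\prod_{i\text{ internal}}(1+o_i)^{1/2}.
\]
The equality holds because the path $i\mapsto o_i$ crosses each height equally often in both directions. The inequality follows by taking the geometric mean. So the factors $\varrho$ cancel the number of pairings. The choice of cuts contributes at most $2^I$.

\paragraph{The integrals.}
Let $\mathbb E$ be the expectation for independent $k_b$, uniformly distributed in the ball of radius $\mu_{j+1}$. By~\eqref{eq:data}, integration against $\prod_bv(k_b)^2\ud k_b$ is bounded by $(Cg^2L^3\mu^2)^\ell\,\mathbb E$. Uniformly in $B\in\R^3$ we have
\begin{equation}\label{eq:E}
\mathbb E\,(\kappa|k_b-B|/\mu)^{-a}\lesssim\kappa^{-a}\qquad(0\le a\le2).
\end{equation}
This also applies to $y(q_i)^{-a}$ at any cut, since $\xi_i$ then contains some $k_b$. By independence and the Cauchy--Schwarz inequality,
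\[
(\mathbb E\,\Theta^8)^{1/8}\le(C_1\kappa^{-1/4})^\ell,\qquad(\mathbb E\,\sigma^{8/7})^{7/8}\lesssim1 .
\]
Here and below $C_1$ may depend on $g$ and $L$.

We apply H\"older's inequality under the $\nu$-integral in~\eqref{eq:term}. The factors at the external legs do not depend on the $k_b$, so the result has the form~\eqref{eq:norm}. For $n\le1$ we simply drop these factors. All the constants $C^I$ combine to $C_0^{n+2\ell}$ with an absolute $C_0$, and we choose $A=2C_0$. The terms with $\ell$ lines and a given $\varepsilon$ then have total norm
\begin{equation}\label{eq:sum}
|\cdot|_j^+\lesssim\varepsilon\,(C_1\kappa^{-1/4})^\ell ,
\end{equation}
uniformly in $n$. This proves convergence of the series, and $|U_0|_j^+\lesssim\kappa^{-1/4}$. The terms that are not bare contribute $O(\delta\kappa^{-1/4})=O(\kappa^{-17/8})$.

For part~b), write the difference of two products as a sum of at most $2I$ products, in each of which one factor is a difference. By~\eqref{eq:G} and $1-6s\ge\frac34$, the bound~\eqref{eq:split} still applies. We obtain~\eqref{eq:sum} with $\varepsilon=d$, which proves~b).

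\paragraph{The bare terms.}
In a bare term every gap is a cut, and there are no factors $\br{q_i}^s$ to absorb. The first and last legs are internal and $o_1=o_{I-1}=1$. So the factors $\varrho$ of gaps $1$ and $I-1$ were not needed above. This leaves decay that we have not used:
\begin{itemize}
\item For $I\ge4$, gaps $1$ and $I-1$ each retain the exponent $\frac34-s$, and gap $2$ retains $\frac14-s$.
\item For $I=3$ we have $n=1$, so the external leg needs no factor $\theta$. Both gaps retain the exponent $\frac78-s$.
\end{itemize}
In both cases the exponents add up to more than $\frac{17}{10}$. The product of the unused factors and $\sigma$ is therefore at most $C\sum_iy(q_i)^{-17/10}$, with a sum over at most four cuts. By~\eqref{eq:E}, its norm in $L^{8/7}(\mathbb E)$ is $O(\kappa^{-17/10})$.

So for bare terms with $I\ge3$, the bound~\eqref{eq:sum} holds with $\varepsilon=\kappa^{-17/10}$. Their sum is $O(\kappa^{-39/20})$. If $n=0$, then $\ell\ge2$ and their sum is $O(\kappa^{-11/5})$, which is $O(\kappa^{-17/8})$.

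The only remaining bare term is $\Sigma$. By the improved exponent in~\eqref{eq:G}, we have $|\partial^\alpha G|\le C\mu^{-1}y^{-2+4s}$ for $1\le|\alpha|\le2$. Hence $|\partial^\alpha\Sigma|_j^+\lesssim\kappa^{-2+4s}\le\kappa^{-39/20}$. This proves~a). \qed

\begin{thebibliography}{99}
\bibitem{BFS} V.~Bach, J.~Fr\"ohlich, I.~M.~Sigal. Renormalization group analysis of spectral problems in quantum field theory. \emph{Adv. Math.} 137 (1998), 205--298.
\bibitem{BS} P.~M.~Bleher, Ya.~G.~Sinai. Investigation of the critical point in models of the type of Dyson's hierarchical models. \emph{Commun. Math. Phys.} 33 (1973), 23--42.
\bibitem{Ch} T.~Chen. Infrared renormalization in non-relativistic QED and scaling criticality. \emph{J. Funct. Anal.} 254 (2008), 2555--2647.
\bibitem{DP} D.-A.~Deckert, A.~Pizzo. Ultraviolet properties of the spinless, one-particle Yukawa model. \emph{Commun. Math. Phys.} 327 (2014), 887--920.
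\bibitem{FHV} M.~Falconi, B.~Hinrichs, J.~Valent\'in Mart\'in. Wave function renormalization for particle-field interactions. arXiv:2603.07045 (2026).
\bibitem{FMRS} J.~Feldman, J.~Magnen, V.~Rivasseau, R.~S\'en\'eor. A renormalizable field theory: the massive Gross--Neveu model in two dimensions. \emph{Commun. Math. Phys.} 103 (1986), 67--103.
\bibitem{Fr} J.~Fr\"ohlich. Existence of dressed one electron states in a class of persistent models. \emph{Fortschr. Phys.} 22 (1974), 159--198.
\bibitem{GK} K.~Gaw\c{e}dzki, A.~Kupiainen. Gross--Neveu model through convergent perturbation expansions. \emph{Commun. Math. Phys.} 102 (1985), 1--30.
\bibitem{Gr72} L.~Gross. Existence and uniqueness of physical ground states. \emph{J. Funct. Anal.} 10 (1972), 52--109.
\bibitem{Gr73} L.~Gross. The relativistic polaron without cutoffs. \emph{Commun. Math. Phys.} 31 (1973), 25--73.
\bibitem{La} J.~Lampart. Hamiltonians for polaron models with subcritical ultraviolet singularities. arXiv:2203.07253 (2022).
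\bibitem{Mo} J.~S.~M{\o}ller. The translation invariant massive Nelson model: I. The bottom of the spectrum. \emph{Ann. Henri Poincar\'e} 6 (2005), 1091--1135.
\bibitem{Ne} E.~Nelson. Interaction of nonrelativistic particles with a quantized scalar field. \emph{J. Math. Phys.} 5 (1964), 1190--1197.
\bibitem{Sch} J.~Schmidt. On a direct description of pseudorelativistic Nelson Hamiltonians. \emph{J. Math. Phys.} 60 (2019), 102303.
\bibitem{Sl} A.~D.~Sloan. The polaron without cutoffs in two space dimensions. \emph{J. Math. Phys.} 15 (1974), 190--201.
\end{thebibliography}

\end{document}
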